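# Garbling Deterministic Branching Programs Below the Quadratic Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the communication that $k$ parties need in order to reveal the output of a deterministic branching program, and nothing else, by sending one message each. The classical protocols of Ishai and Kushilevitz are quadratic in the size $s$ of the program. We give a perfectly private protocol in which every party sends a single permutation of $2s+2$ points. For every fixed $k\ge2$, this determines the worst-case cost to be $\Theta(s\log s)$. We also give protocols whose cost does not depend on the number of parties, and which are therefore information-theoretic garbling schemes. They have size $\widetilde O(sd)$ for programs of depth $d$, and size $\widetilde O((wL)^{5/3})$ for layered programs of width $w$ and length $L$. All protocols are unconditional and run in polynomial time.

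## 1. Introduction

A basic task in secure computation is to disclose the value of a function without disclosing its arguments. In the model of *private simultaneous messages* (PSM) [FKN94, IK97], $k$ parties hold inputs $x_1,\dots,x_k$ and share a random string. Each of them sends one message to a referee, who does not know that string. The referee must learn $f(x_1,\dots,x_k)$ and nothing more. If every party holds one bit, such a protocol is called a *decomposable randomized encoding*, or an *information-theoretic garbling* of $f$. These objects are used in constant-round secure computation and in parallel cryptography; see the surveys [Ish13, App17].

Branching programs are the main general model for which efficient protocols are known without computational assumptions. They capture formulas, decision diagrams, finite automata and logarithmic space. The known protocols, however, square the size of the program. To our knowledge, this overhead has not been reduced since the work of Ishai and Kushilevitz [IK97, IK02], even for deterministic programs and two parties.

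In this article, we show that the overhead for deterministic programs is only logarithmic when the number of parties is fixed. For an unbounded number of parties, we break the quadratic bound for shallow programs and for all layered programs.

### Previous Results on Branching Programs

Table 1 lists the known bounds together with ours. A program is *binary* if each node tests one input bit. In a general program, the successor of a node may depend on the whole input of one party.

| Programs | Parties | Total communication | Reference |
|---|---|---|---|
| size $s$ | $k$ | $O(ks^2)$ | [IK97] |
| binary, size $s$ | any number | $O(s^2)$ | [IK02] |
| products of $L$ permutations of $w$ points | any number | $O(Lw\log w)$ | [Kil88, FKN94] |
| size $s$ | $k$ | $O(ks\log s)$ | Theorem 3.1 |
| size $s$, depth $d$ | any number | $\widetilde O(sd)$ | Theorem 4.1 |
| layered, width $w$, length $L$ | any number | $\widetilde O((wL)^{5/3})$ | Corollary 5.3 |
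| oblivious, width $w$, length $L$ | any number | $\widetilde O((wL)^{3/2})$ | Corollary 5.3 |

*Table 1: Communication in bits. The first two rows also cover counting programs modulo a fixed prime.*

Kilian [Kil88] showed how to randomize a product of group elements. Feige, Kilian and Naor [FKN94] built on this technique to obtain polynomial-size protocols for nondeterministic logarithmic space. Ishai and Kushilevitz [IK97] obtained the bound $O(ks^2)$. Their later encoding [IK02] can be decomposed at a cost of $O(s)$ bits per edge, which gives the second row of the table.

### Determinants vs. Cycle Types

The protocols of [IK97, IK02] express the output through a matrix with about $s$ rows. This matrix is sparse for a deterministic program, but randomizing it destroys the sparsity.

We use a permutation instead, whose description remains short after randomization. The connection between deterministic computations, forests and cycles of permutations is well known in complexity theory [CM87, LMT00]. We use it in the form of a lemma of Dénes [Dén59]. The obstacle to a private protocol is that the lengths of the cycles depend on the input. We remove this dependence by joining two copies of the program crosswise, and then apply Kilian's randomization.

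### Sequential vs. Balanced Evaluation

Our other two protocols repeatedly replace a value that is to be revealed by values that depend on smaller parts of the program. In both, a replacement increases the dimensions of the values only by an additive term. Kolesnikov [Kol05] obtained growth of this kind for Boolean formulas.

The sequential protocol follows the computation through private table lookups. This strategy appears in the interactive protocols of Naor and Nissim [NN01]. It also appears, with additive growth per layer, in the computationally secure scheme of Ishai and Paskin [IP07]. Our lookup is non-interactive and unconditional. It applies linear forms to a masked address, an idea familiar from protocols based on matching vectors [LVW17].

The balanced protocol arranges the transition matrices of the layers in a product of logarithmic height. At each product it uses a matrix version of a standard multiplication gadget [Bea91, AIK14].

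### Further Related Work

For formulas of size $s$, encodings of size $s\cdot2^{O(\sqrt{\log s})}$ follow from [CFIK03, Kol05]. Ball, Crawford-Kahrl, Podolskii and Prior [BCKPP26] study symmetric functions. Ball, Podolskii and Prior [BPP26] recently proved that every function of $n$ bits has a garbling of size $n^{O(\log n)}$, with running time $2^{O(n)}$. Their result does not improve the bounds for programs of polynomial size. The largest known lower bounds for garbling are $\Omega(n^2/\log n)$ for explicit functions [BHI+20] and $\Omega(n^2)$ for non-explicit ones [HW26].

### Contributions

Section 3 gives the protocol with $O(s\log s)$ bits per party and proves it optimal for every fixed number of parties. For binary programs, the gap to the lower bound is a factor $O(\log s)$. The protocol also garbles any program on $n$ input bits in size $O(ns\log s)$. For $s=n^c$ with $c>1$, this lowers the exponent of $s$ from $2$ to $1+1/c$.

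Section 4 gives a garbling of size $O(sd\log^2s\log\log s)$ for depth $d$, which is near-linear for polylogarithmic depth. Section 5 treats narrow programs and combines the two bounds into a subquadratic bound for all layered programs.

We do not obtain a subquadratic bound in every case. Deep, non-layered programs with nearly as many parties as nodes remain open.

## 2. Preliminaries

Logarithms are to base two, and inside asymptotic notation they are taken to be at least one. The notation $\widetilde O$ hides polylogarithmic factors. We write $[k]=\{1,\dots,k\}$, and $\mathbf 1[\mathcal E]$ for the truth value of a statement $\mathcal E$.

### Branching Programs

Party $i\in[k]$ holds an input $x_i$ from a finite set, and $x=(x_1,\dots,x_k)$. A *program* is a directed acyclic graph with node set $V$ and exactly two sinks $t_0,t_1$. The other nodes are *inner nodes*, and one of them is the *start node* $v_0$. The *size* of the program is $s=|V|$.

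Every inner node $v$ has an *owner* among the parties. A public rule maps the input of the owner to an out-neighbor $\operatorname{next}_x(v)$ of $v$. Iterating $\operatorname{next}_x$ from any node leads to a sink. The program computes the Boolean function $f$ for which the sink reached from $v_0$ is $t_{f(x)}$.

The *depth* is the largest number of inner nodes on a directed path. A program is *layered*, with *length* $L$ and *width* $w$, if $V$ is partitioned into layers $V_1,\dots,V_{L+1}$ such that

- every layer has at most $w$ nodes;
- $v_0\in V_1$ and $V_{L+1}=\{t_0,t_1\}$; and
- every edge goes from some layer to the next one.

A layered program is *oblivious* if, for each $i\le L$, all nodes of $V_i$ have the same owner.

### Encodings and Protocols

Let $F$ be a function on a finite domain, and let $r$ be uniform on a finite set. A map $E(z;r)$ *encodes* $F$ if the following two conditions hold.

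- **Correctness.** A fixed decoder recovers $F(z)$ from $E(z;r)$, for all $z$ and $r$.
- **Privacy.** The distribution of $E(z;r)$ depends only on $F(z)$.

For an encoding $E$, we write $\operatorname{Sim}_E(y)$ for the distribution of $E(z;r)$ when $F(z)=y$.

A *protocol* for $f$ is an encoding of the form
$$E(x;r)=\big(E_1(x_1;r),\dots,E_k(x_k;r)\big).$$
Its *size* is the total length of the $k$ messages, each of which has a fixed length.

An encoding is *node-wise* if it consists of an *offline part*, which depends only on $r$, and one message for each inner node $v$, which depends only on $r$ and $\operatorname{next}_x(v)$. A node-wise encoding gives a protocol of the same size for any number of parties. Each owner sends the messages of its nodes, and the first party also sends the offline part.

In all our constructions, the shared randomness consists of uniform bits, residues and permutations. Given this randomness and the successors of the nodes, the messages and the decoder are computable in time polynomial in $s$ and $k$.

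### Rules for Building Encodings

We use three standard rules; compare [AIK06].

**Lemma 2.1.**

(a) *Let $F$ take values in $\mathbb F_2^\ell$, and let $E(z;r)=(A,B)$. Suppose that $A$ is uniform on the same finite set for every $z$, and that $F(z)=B+\varphi(A)$ always holds for a fixed function $\varphi$. Then $E$ encodes $F$.*

(b) *Let $\rho_1,\dots,\rho_m\in\mathbb F_2^\ell$ be uniform subject to having sum zero. Then $(y_1+\rho_1,\dots,y_m+\rho_m)$ encodes $y_1+\dots+y_m$.*

(c) *Suppose that $\big(E_0(z;r),H(y(z,r))\big)$ encodes $F$, and that $G(y;r')$ encodes $H$. Then $\big(E_0(z;r),G(y(z,r);r')\big)$ encodes $F$, where $r'$ is independent of $r$.*

*Proof.* In (a), the decoder outputs $B+\varphi(A)$. The pair $(A,B)$ is distributed as a uniform $A$ together with $F(z)+\varphi(A)$. Statement (b) is the special case in which $A$ consists of the first $m-1$ entries.

In (c), the decoder first decodes $G$ and then the original encoding. For fixed $z$ and $r$, the new second component has distribution $\operatorname{Sim}_G(H(y(z,r)))$. Hence the new encoding arises from the original one by a fixed randomized map, and its distribution depends only on $F(z)$. ∎

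In (c), the argument $y$ may contain randomness from earlier steps. The decoder of $G$ does not have access to that randomness.

## 3. One Permutation per Party

The goal of this section is the following theorem.

**Theorem 3.1.** *Every function computed by a $k$-party program of size $s$ has a protocol in which each message is a permutation of $2s+2$ points. In particular, each party sends at most $(2s+2)\lceil\log(2s+2)\rceil$ bits.*

### 3.1 Outline of the Proof

On input $x$, the edges from $v$ to $\operatorname{next}_x(v)$ form two trees, rooted at the two sinks. View each edge as a transposition. The product of these transpositions has the two trees as its cycles, *whatever the order of the factors*. Each party can therefore multiply its own transpositions first, regardless of where its nodes lie in the program.

Kilian's randomization can hide everything about the product except its cycle type. This type still reveals the sizes of the two trees. We therefore take two copies of the program and join the accepting tree of each copy to the rejecting tree of the other. Both resulting trees have exactly $s$ nodes. Two additional leaves then record the output.

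### 3.2 From Programs to Cycle Types

Let
$$\Omega=(V\times\{0,1\})\cup\{\star_1,\star_2\},$$
so that $|\Omega|=2s+2$. We define an undirected graph $G_x$ on $\Omega$. For each inner node $v$ and each $c\in\{0,1\}$, it has the edge
$$\{(v,c),(\operatorname{next}_x(v),c)\},$$
which we assign to the owner of $v$. It also has four fixed edges, which we assign to the first party:
$$\{(t_0,0),(t_1,1)\},\qquad\{(t_1,0),(t_0,1)\},\qquad\{\star_1,(v_0,0)\},\qquad\{\star_2,(t_1,0)\}.$$
Each party knows its edges from its own input.

**Lemma 3.2.** *The graph $G_x$ is a forest with two trees. Their sizes are $s+1$ and $s+1$ if $f(x)=0$, and $s$ and $s+2$ if $f(x)=1$.*

*Proof.* Let $R_b$ be the set of nodes from which $\operatorname{next}_x$ leads to $t_b$. As the program is acyclic, $R_0$ and $R_1$ partition $V$. They are the components of the graph with the edges $\{v,\operatorname{next}_x(v)\}$.

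Without $\star_1$ and $\star_2$, the components of $G_x$ are therefore
$$C_0=(R_0\times\{0\})\cup(R_1\times\{1\}),\qquad C_1=(R_1\times\{0\})\cup(R_0\times\{1\}).$$
Each has $|R_0|+|R_1|=s$ vertices. The leaf $\star_2$ is attached to $C_1$. Since $v_0\in R_{f(x)}$, the leaf $\star_1$ is attached to $C_{f(x)}$. This gives the stated sizes.

Finally, $G_x$ has $2(s-2)+4=|\Omega|-2$ edges and two components, so it is a forest. ∎

**Lemma 3.3 (Dénes [Dén59]).** *Multiply the transpositions given by the edges of a forest, once each and in any order. The cycles of the product, viewed as sets, are the vertex sets of the trees.*

*Proof.* We add the edges in the given order. Initially, all cycles and all components are singletons. Each new edge joins two different components, and thus, by induction, two different cycles. Multiplying a permutation by a transposition of points in different cycles merges these two cycles and leaves the others unchanged. ∎

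Let $\pi_i(x_i)\in\operatorname{Sym}(\Omega)$ be the product of the transpositions assigned to party $i$, in a fixed order. By the two lemmas, the permutation
$$\pi(x)=\pi_1(x_1)\cdots\pi_k(x_k)$$
has cycle type $(s+1,s+1)$ if $f(x)=0$, and cycle type $(s,s+2)$ if $f(x)=1$.

**Example 3.4.** Let $v_0$ be the only inner node, so that $s=3$. If it points to $t_0$, the two cycles have the vertex sets
$$\{\star_1,(v_0,0),(t_0,0),(t_1,1)\}\quad\text{and}\quad\{\star_2,(t_1,0),(v_0,1),(t_0,1)\}.$$
If it points to $t_1$, they have the vertex sets
$$\{(t_0,0),(v_0,1),(t_1,1)\}\quad\text{and}\quad\{\star_1,\star_2,(v_0,0),(t_1,0),(t_0,1)\}.$$

### 3.3 The Protocol

The parties share independent uniform permutations $r_0,\dots,r_{k-1}\in\operatorname{Sym}(\Omega)$ and put $r_k=r_0$. Party $i$ sends
$$\mu_i=r_{i-1}\,\pi_i(x_i)\,r_i^{-1}.$$
The referee outputs $1$ if $\mu_1\cdots\mu_k$ has a cycle of length $s$, and $0$ otherwise.

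*Proof of Theorem 3.1.* The product of the messages is $\sigma=r_0\pi(x)r_0^{-1}$. It has the same cycle type as $\pi(x)$, so the referee is correct.

For every fixed $r_0$, the map $(r_1,\dots,r_{k-1})\mapsto(\mu_1,\dots,\mu_{k-1})$ is a bijection. Hence the first $k-1$ messages are uniform and independent of $r_0$, and thus of $\sigma$. The permutation $\sigma$ is uniform in the conjugacy class of $\pi(x)$, which consists of all permutations of that cycle type. The last message is
$$\mu_k=(\mu_1\cdots\mu_{k-1})^{-1}\sigma.$$
The joint distribution of the messages therefore depends only on the cycle type of $\pi(x)$, and hence only on $f(x)$. ∎

### 3.4 Optimality

The matching lower bound is the usual indexing argument, and it does not use privacy.

**Proposition 3.5.** *For every power of two $m\ge2$, there is a two-party program of size $2m+3$ and depth $3$ for which every protocol has size at least $m\log m$.*

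*Proof.* The first party holds a table $g\colon[m]\to\{0,1\}^{\log m}$. The second party holds a pair $(i,j)$, and the output is bit $j$ of $g(i)$.

The start node belongs to the second party and leads to the $i$-th of $m$ nodes of the first party. That node leads to one of $m$ nodes of the second party, namely the one named $g(i)$. This last node leads to the sink given by bit $j$ of its name.

Fix the shared randomness of a protocol. If two different tables produced the same message, the referee would err on one of them at a position where they differ. The first party thus has $m^m$ different messages. ∎

Adding idle parties, we obtain the following.

**Corollary 3.6.** *For every fixed $k\ge2$, the worst-case size of an optimal protocol, over all $k$-party programs of size at most $s$, is $\Theta(s\log s)$.*

For binary programs, the same argument applies to the equality of two $m$-bit strings. This function has a program of size $3m+2$ and needs $m$ bits of communication, which gives the lower bound $\Omega(s)$.

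## 4. Programs of Small Depth

The size of the preceding protocol grows with the number of parties. We now replace this factor by the depth of the program.

**Theorem 4.1.** *Every program of size $s$ and depth $d$ has a node-wise encoding of size $O(sd\log^2s\log\log s)$.*

We first encode a single lookup in a table whose entries belong to different nodes. The part of this encoding that depends on the index is only additively longer than a table entry. It can therefore serve as the table entry of the preceding lookup.

### 4.1 Lookups in a Distributed Table

Put
$$h=\lceil\log s\rceil,\qquad Z=\mathbb Z/(h+1)\mathbb Z,\qquad g=h\lceil\log(h+1)\rceil.$$
An element of $Z^h$ can be written with $g$ bits. Give every node $v$ a distinct public address $\bar v\in\{0,1\}^h$, which we also regard as an element of $Z^h$. Define the linear form
$$\phi_v(q)=\sum_{j=1}^h(-1)^{\bar v_j}q_j\qquad(q\in Z^h).$$

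**Lemma 4.2.** *For all nodes $u,v$ and all $\alpha\in Z^h$, we have $\phi_v(\bar u+\alpha)=\phi_v(\bar v+\alpha)$ if and only if $u=v$.*

*Proof.* The difference of the two sides is $\sum_j(-1)^{\bar v_j}(\bar u_j-\bar v_j)$. Its $j$-th term is $1$ if $\bar u_j\ne\bar v_j$, and $0$ otherwise. The sum is thus the Hamming distance of the two addresses. This distance lies between $0$ and $h$, so it vanishes in $Z$ only if $u=v$. ∎

**Lemma 4.3.** *Fix $W\subseteq V$ and $\ell\ge1$. Consider the function*
$$\big(u,m,(c_v)_{v\in W}\big)\longmapsto m+\sum_{v\in W}\mathbf 1[u=v]\,c_v,$$
*where $u\in V$ and $m,c_v\in\mathbb F_2^\ell$. It has an encoding that consists of*

- *a* selector *of $\ell+g$ bits, which depends only on $u$, $m$ and the randomness; and*
- *for each $v\in W$, a message of $(h+1)\ell$ bits, which depends only on $c_v$ and the randomness.*

*Proof.* Choose $\alpha\in Z^h$ and vectors $\rho_{v,z}\in\mathbb F_2^\ell$, for $v\in W$ and $z\in Z$, uniformly and independently. The message for $v$ consists of the $h+1$ vectors
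$$y_{v,z}=\rho_{v,z}+\mathbf 1\big[z=\phi_v(\bar v+\alpha)\big]\,c_v\qquad(z\in Z).$$
The selector is the pair $(q,\kappa)$ with
$$q=\bar u+\alpha,\qquad\kappa=m+\sum_{v\in W}\rho_{v,\phi_v(q)}.$$
By Lemma 4.2,
$$\kappa+\sum_{v\in W}y_{v,\phi_v(q)}=m+\sum_{v\in W}\mathbf 1[u=v]\,c_v.$$

For every input, $q$ is uniform. Conditioned on $\alpha$, the vectors $y_{v,z}$ are uniform and independent, because each has its own mask. Hence $A=(q,(y_{v,z})_{v,z})$ is uniform. The sum on the left is a fixed function of $A$, so Lemma 2.1(a) applies with $B=\kappa$. ∎

### 4.2 Following the Computation

The *level* of an inner node $v$ is the largest number of inner nodes on a directed path that ends in $v$. Levels lie in $[d]$ and increase strictly along edges between inner nodes. Let $W_i$ be the set of nodes of level $i$. For an input $x$, put $u_0=v_0$ and, for $i\in[d]$,
$$u_i=\begin{cases}\operatorname{next}_x(u_{i-1})&\text{if }u_{i-1}\in W_i,\\ u_{i-1}&\text{otherwise.}\end{cases}$$
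By induction, $u_i$ is a sink or has level greater than $i$. In particular, $u_d=t_{f(x)}$.

*Proof of Theorem 4.1.* Let $\ell_i=1+(d-i)g$. For $i=d,d-1,\dots,0$, we construct a table $T_i\colon V\to\mathbb F_2^{\ell_i}$ that depends only on the shared randomness. We maintain the following invariant.

**Invariant.** The value $T_i(u_i)$, together with one message for each node of level greater than $i$, encodes $f(x)$. The message for $v$ depends only on $\operatorname{next}_x(v)$ and the randomness.

For $i=d$, take $T_d(v)=\mathbf 1[v=t_1]$. Now assume that the invariant holds for some $i\ge1$. Put
$$c_v=T_i(\operatorname{next}_x(v))\quad(v\in W_i),\qquad m(u)=\mathbf 1[u\notin W_i]\,T_i(u)\quad(u\in V).$$
The definition of $u_i$ gives
$$T_i(u_i)=m(u_{i-1})+\sum_{v\in W_i}\mathbf 1[u_{i-1}=v]\,c_v.$$
We replace this value by the encoding of Lemma 4.3, using fresh randomness. By Lemma 2.1(c), the result still encodes $f(x)$.

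The new message for $v\in W_i$ depends on $x$ only through $\operatorname{next}_x(v)$. For every $u\in V$, let $T_{i-1}(u)$ be the selector that the fresh randomness produces for the pair $(u,m(u))$. This table does not depend on $x$, and its entries have $\ell_i+g=\ell_{i-1}$ bits. The selector in our encoding is exactly $T_{i-1}(u_{i-1})$. Thus the invariant holds for $i-1$.

At the end, $T_0(u_0)=T_0(v_0)$ depends only on the randomness and forms the offline part. Each inner node has exactly one message, of at most $(h+1)(1+dg)$ bits. The total size is at most
$$s(h+1)(1+dg)=O(sd\log^2s\log\log s).$$
The $d+1$ tables have polynomial size and are computable in polynomial time. ∎

**Example 4.4.** Consider pointer chasing through $d$ tables with $N$ entries each, where the last table contains bits. Let every entry belong to a different party. The program has at most $dN+2$ nodes, so the protocol has size $\widetilde O(d^2N)$. For polylogarithmic $d$, this is within a polylogarithmic factor of the input length.

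## 5. Layered Programs

A long program is expensive for Theorem 4.1, because the tables grow once per level. If the program is narrow, we can instead split it into halves recursively, so that only logarithmically many growth steps occur.

**Theorem 5.1.** *Consider a layered program of size $s$, width $w$ and length $L$, and put*
$$K=\Big(1+\frac w2\lceil\log L\rceil\Big)^2.$$
*The program has a node-wise encoding of size at most $sK$. If it is oblivious, it has a protocol of size at most $LK$.*

### 5.1 Splitting a Product

All matrices in this section are over $\mathbb F_2$. Number the nodes within each layer. For $i\in[L]$, let $X_i$ be the $w\times w$ matrix whose row for $v\in V_i$ is the unit vector of $\operatorname{next}_x(v)$. Unused rows are zero. For an interval $I\subseteq[L]$, let $X_I$ be the product of the matrices $X_i$ with $i\in I$, in increasing order. Then
$$f(x)=e_{v_0}^{\mathsf T}X_{[L]}\,e_{t_1}.$$

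A *block* for $I$ of shape $a\times b$ is a matrix
$$M+PX_IQ,$$
where $M$, $P$ and $Q$ depend only on the shared randomness and have shapes $a\times b$, $a\times w$ and $w\times b$, respectively. Thus $f(x)$ is a block for $[L]$ of shape $1\times1$.

**Lemma 5.2.** *Let an interval $I$ be split into a nonempty initial part $I'$ and a nonempty final part $I''$. In any encoding of $f$, a block for $I$ of shape $a\times b$ can be replaced by a block for $I'$ of shape $a\times(b+w)$ and a block for $I''$ of shape $(a+w)\times b$.*

*Proof.* Put $Y=PX_{I'}$ and $Y'=X_{I''}Q$, so that the block equals $M+YY'$. Choose independent uniform matrices $\alpha,\beta,\gamma$ of shapes $a\times w$, $w\times b$ and $a\times b$. Define
$$D_1=Y+\alpha,\qquad D_2=Y'+\beta,\qquad D_3=Y\beta+\gamma,\qquad D_4=\alpha Y'+\alpha\beta+\gamma+M.$$
For all $M,Y,Y'$, the triple $(D_1,D_2,D_3)$ is uniform, and
$$D_1D_2+D_3+D_4=M+YY'.$$
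By Lemma 2.1(a), the four matrices encode the function $(M,Y,Y')\mapsto M+YY'$. By Lemma 2.1(c), they can replace the block.

It remains to group them into two blocks. With $\mathrm{Id}$ denoting the $w\times w$ identity matrix, we have
$$\begin{pmatrix}D_1&D_3\end{pmatrix}=\begin{pmatrix}\alpha&\gamma\end{pmatrix}+P\,X_{I'}\begin{pmatrix}\mathrm{Id}&\beta\end{pmatrix},$$
$$\begin{pmatrix}D_2\\D_4\end{pmatrix}=\begin{pmatrix}\beta\\\alpha\beta+\gamma+M\end{pmatrix}+\begin{pmatrix}\mathrm{Id}\\\alpha\end{pmatrix}X_{I''}\,Q.$$
These are blocks of the stated shapes. ∎

### 5.2 A Product of Logarithmic Height

*Proof of Theorem 5.1.* Start with the single block $f(x)$. As long as some block belongs to an interval with at least two elements, split this interval as evenly as possible and apply Lemma 5.2. We end with an encoding that has one block for each $i\in[L]$.

Each final block results from at most $\lceil\log L\rceil$ splits, and each split increases the sum of the two dimensions by $w$. A final block of shape $a\times b$ thus satisfies
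$$a+b\le2+w\lceil\log L\rceil,$$
and so $ab\le K$.

In an oblivious program, the owner of $V_i$ can compute and send the block for $i$. This gives a protocol of size at most $LK$.

In general, the block for $i$ equals
$$M+\sum_{v\in V_i}P_{*,v}\,Q_{\operatorname{next}_x(v),*},$$
where $P_{*,v}$ is a column of $P$ and $Q_{u,*}$ is a row of $Q$. Add $M$ to one of the summands and apply Lemma 2.1(b) and (c). This gives one message of at most $K$ bits for each $v\in V_i$. The message depends only on $\operatorname{next}_x(v)$ and the randomness. ∎

### Combining the Bounds

Every layered program is either short enough for Theorem 4.1 or narrow enough for Theorem 5.1.

**Corollary 5.3.** *Consider a layered program of width $w$ and length $L$, and put $S=wL$. For any number of parties, it has a protocol of size*
$$O(S^{5/3}\log^2S\log\log S).$$
*If the program is oblivious, it has a protocol of size*
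$$O(S^{3/2}\log^2S\log\log S).$$

*Proof.* The program has at most $S+2$ nodes and depth at most $L$. Theorem 4.1 gives size $O(SL\log^2S\log\log S)$, and Theorem 5.1 gives size $O(Sw^2\log^2S)$. The first claim follows from
$$\min(L,w^2)\le L^{2/3}(w^2)^{1/3}=S^{2/3}.$$
For an oblivious program, Theorem 5.1 gives size $O(Sw\log^2S)$, and $\min(L,w)\le S^{1/2}$. ∎

## 6. Conclusion and Further Directions

For a fixed number of parties, a deterministic branching program of size $s$ can be evaluated privately with $O(s\log s)$ bits, and this is optimal in the worst case. For arbitrarily many parties, we obtained near-linear size for programs of polylogarithmic depth or width, and subquadratic size for all layered programs.

The main remaining question is whether every binary program has a garbling of size $O(s^{2-\varepsilon})$ for some fixed $\varepsilon>0$. Our results answer it when the number of variables or the depth is at most $s^{1-\delta}$ for a fixed $\delta>0$, and when the program is layered with $wL=O(s)$. They do not cover general programs in which both parameters are close to $s$. Making such a program layered can increase its size quadratically.

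A second question concerns nondeterministic and counting programs with few edges. Sections 3 and 4 both rely on each node having a single active successor. We do not know whether two parties can evaluate these more general programs with communication near-linear in the number of edges.
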